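\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\pie}{\mathsf{p}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ZZ}{\mathbb{Z}}
\begin{document}
\title{Multiplicity one for the $\ell$-modular theta correspondence in type I\\ and signed partial permutations}
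\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $\overline{\mathbb F}_\ell$-theta correspondence of a symplectic-orthogonal or unitary dual pair over a $p$-adic field is multiplicity free for every odd prime $\ell\neq p$, banal or not. This is false in type II. We then describe how the correspondence fails to be a bijection. Suppose that the residue cardinality $q$ has odd order $d$ modulo $\ell$, and that the pair has equal rank modulo $d$, which is no condition if $q\equiv1\bmod\ell$. Then the correspondence is built from a partial bijection and from the action of two hyperoctahedral groups on signed partial permutations. Each multiplicity is a product of two modular Pieri coefficients.
\end{abstract}

\section{Introduction}
Throughout, $F$ is a finite extension of $\mathbb Q_p$ with residue cardinality $q$, $\ell\ne p$ is an odd prime, $k=\overline{\mathbb F}_\ell$, and $d$ is the order of $q$ in $k^\times$. Let $E$ be $F$ or a quadratic extension of $F$. Let $W$ be an $\epsilon$-hermitian and $V$ a $(-\epsilon)$-hermitian space over $E$, with isometry groups $G(W)$ and $G(V)$. A symplectic group is replaced by its metaplectic cover if the other space has odd dimension, and its representations are then genuine. For irreducible smooth $k$-representations $\pi$ of $G(W)$ and $\pi'$ of $G(V)$ put
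\[m(\pi,\pi')=\dim_k\Hom(\omega_{W,V},\pi\otimes\pi'),\]
where $\omega_{W,V}$ is the Weil representation. We say that $\pi$ and $\pi'$ \emph{correspond} if $m(\pi,\pi')\neq0$.

With complex coefficients, Howe duality consists of two statements: $m(\pi,\pi')\le1$, and the correspondence is a partial bijection. Both are due to Waldspurger \cite{Wal90} for $p\ne2$. In general the first is due to Li, Sun and Tian \cite{LST} and the second to Gan and Takeda \cite{GT}. The study of congruences between theta lifts leads to the same questions over $k$. Trias \cite{Tri} proved Howe duality for all but finitely many $\ell$, and Droschl \cite{DroB} proved it for strongly banal $\ell$. For the other primes, Trias gave an example with $\ell\mid q-1$ in which the correspondence is not a bijection. In type II, Droschl \cite{DroA} found unbounded multiplicities and related them to partial permutations. For instance, if $\ell\mid q-1$, then the Dirac measure and the Haar measure on $F$ are both $F^\times$-invariant.

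Our first result is that such multiplicities never occur in type I.

\begin{theorem}\label{T1}
For every odd prime $\ell\neq p$, every pair $(W,V)$ and all irreducible $\pi,\pi'$, we have $m(\pi,\pi')\le1$.
\end{theorem}

It remains to say which representations correspond. In the other results we assume $p\neq2$ if one of the groups is metaplectic. Put
\[c=c(W,V)=\dim V-\dim W-\epsilon_W,\]
where $\epsilon_W$ is $1$, $-1$ or $0$ according as $W$ is symplectic, quadratic, or $E\ne F$. The equal rank case is $c=0$. In \S\ref{S:temp} we attach to $c$ a substitute for the real part of an exponent. It gives notions of \emph{positive} representation $\tau$ of a general linear group and of \emph{tempered} representation $\rho$ of a classical group. Every irreducible representation is then uniquely a Langlands subrepresentation $L(\tau,\rho)\subseteq\tau\rtimes\rho$. If $d=1$, all representations are tempered.

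\begin{theorem}\label{T2}
For all $\ell$ and $c$, the representations $L(\tau,\rho)$ and $L(\tau',\rho')$ correspond if and only if $\tau\cong\tau'$ and $\rho$ corresponds to $\rho'$.
\end{theorem}

We determine the tempered correspondence under the hypothesis
\begin{equation}\tag{H}\label{H}
d\text{ is odd and divides }c.
\end{equation}
It holds for all pairs if $q\equiv1\bmod\ell$. It holds for $(\mathrm{Mp}_{2n},\mathrm O_{2n+1})$ and $(\mathrm U_n,\mathrm U_n)$ whenever $d$ is odd. Let $\one_d$ be the trivial representation of $\mathrm{GL}_d(E)$. A \emph{core} is a tempered irreducible representation that embeds in no $\one_d\rtimes\rho$. Every tempered irreducible representation embeds in
\[\Pi_r(\pi_0)=\one_d^{\times r}\rtimes\pi_0\]
for a unique $r$ and a unique core $\pi_0$. Let $\cW_r=\{\pm1\}^r\rtimes S_r$. For $\ell$-regular partitions $\alpha$ of $a$ and $\beta$ of $b$, with simple modules $D_\alpha$ and $D_\beta$, the \emph{modular Pieri coefficient} is
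\[\pie(\beta,\alpha)=\dim_k\Hom_{S_b\times S_{a-b}}(D_\alpha,D_\beta\otimes\one),\]
and it is $0$ if $b>a$. For $a<\ell$ it is $1$ if $\alpha/\beta$ is a horizontal strip and $0$ otherwise.

\begin{theorem}\label{T3}
Assume \eqref{H}. Let $\pi\subseteq\Pi_r=\Pi_r(\pi_0)$ and $\pi'\subseteq\Pi'_{r'}=\Pi_{r'}(\pi'_0)$ be tempered irreducible representations of $G(W)$ and $G(V)$, with cores $\pi_0$ and $\pi_0'$.
\begin{enumerate}
\item If $\pi$ and $\pi'$ correspond, so do $\pi_0$ and $\pi'_0$. A core corresponds to at most one core, even if the other space may vary in its Witt tower by multiples of $d$ hyperbolic planes.
\item Suppose that $\pi_0$ and $\pi_0'$ correspond. Then $\End(\Pi_r)\cong k[\cW_r]$ and $\End(\Pi'_{r'})\cong k[\cW_{r'}]$, and $\Hom(\omega_{W,V},\Pi_r\otimes\Pi'_{r'})$ is the module $\cP_{r,r'}$ of signed partial permutations of \S\ref{S:perm}. The irreducible subrepresentations of $\Pi_r$ are labelled by the pairs of $\ell$-regular partitions of total size $r$, and similarly for $\Pi'_{r'}$.
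\item In that case, if $\pi$ and $\pi'$ have labels $(\alpha,\beta)$ and $(\alpha',\beta')$, then
\[m(\pi,\pi')=\pie(\beta,\alpha')\,\pie(\beta',\alpha).\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C}
Under \eqref{H}, Howe duality holds for $(G(W),G(V))$ if and only if $W$ or $V$ has Witt index less than $d$.
\end{corollary}

The rule in (3) has the shape of the Aubert--Michel--Rouquier rule for the complex theta correspondence over a \emph{finite} field \cite{AMR,Pan}. As an example, take $d=1$ and let both cores be representations of the trivial group. The trivial representation of a split even orthogonal group has label $((r'),\emptyset)$. It corresponds to the two representations of $\mathrm{SL}_2(F)$ with labels $((1),\emptyset)$ and $(\emptyset,(1))$, as in the example of Trias.

The proof of Theorem \ref{T1} follows the Gelfand--Kazhdan strategy of \cite{LST}. The obstacle modulo $\ell$ is that a non-unimodular orbit can acquire an invariant measure, on which the MVW involution might act by $-1$. We exclude this by fixing each point with an anti-isometry \emph{of order two}. For Theorem \ref{T3} we take from \cite{DroA} the idea that $\one_d$ is responsible for the new phenomena, and the way of proving that its intertwining operators are regular. The symmetric group action on $\one_d^{\times r}$ found there is a relative of the imaginary Schur--Weyl duality of \cite{KM}. The main new points are that the Heisenberg-type relation \eqref{E:heis} and the Serre-type relation \eqref{E:serre} hold for the Weil representation, and that they determine the whole bimodule. They also carry a core into the stable range, where the doubling argument of \cite{GT} works for all $\ell$.

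We do not treat $\ell=2$ or quaternionic pairs. When \eqref{H} fails we prove only Theorems \ref{T1} and \ref{T2}. We do not make the partial bijection between cores explicit.

\section{The setup}
Representations are smooth and over $k$ unless stated otherwise. We write $\cS(X)$ for the locally constant, compactly supported $k$-valued functions on $X$. A prime marks objects attached to $V$.

\subsection{Signed partial permutations and the hyperoctahedral group}\label{S:perm}
Let $t_1,\dots,t_r\in\cW_r$ be the sign changes and $s_1,\dots,s_{r-1}$ the simple transpositions. Let $\zeta$ be the character with $\zeta(t_i)=-1$ and $\zeta(s_i)=1$. As $\ell$ is odd, the simple $k[\cW_r]$-modules are the
\[D_{\alpha,\beta}=\Ind_{\cW_a\times\cW_b}^{\cW_r}(D_\alpha\otimes\zeta D_\beta),\qquad a=|\alpha|,\quad b=|\beta|,\quad a+b=r.\]
Here $D_{(a)}$ is trivial. Define
\[\cP_{r,r'}=\bigoplus_{j=0}^{\min(r,r')}\Ind_{\cW_{r-j}\times\Delta\cW_j\times\cW_{r'-j}}^{\cW_r\times\cW_{r'}}(\one\otimes\zeta\otimes\one),\]
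where $\Delta$ denotes the diagonal. This module has a basis indexed by signed partial permutations: bijections from a subset of $\{1,\dots,r\}$ to a subset of $\{1,\dots,r'\}$, with a sign on each matched pair. So its dimension $n_{r,r'}$ satisfies
\begin{equation}\label{E:count}
n_{0,r'}=1,\qquad n_{r,r'}=n_{r-1,r'}+2r'\,n_{r-1,r'-1}.
\end{equation}

\begin{lemma}\label{L:pieri}
$\dim_k\Hom(D_{\alpha,\beta}\otimes D_{\alpha',\beta'},\cP_{r,r'})=\pie(\beta,\alpha')\,\pie(\beta',\alpha)$.
\end{lemma}
\begin{proof}
Consider the eigenspace of the sign changes with $a$ signs $+$ and $b$ signs $-$ on the left, and $a'$ signs $+$ and $b'$ signs $-$ on the right. An unsigned partial permutation contributes one line to it if all unmatched points have sign $+$ and matched points have opposite signs. Otherwise it contributes nothing. So the eigenspace is the permutation module of $S_b\times S_{a'}\times S_{b'}\times S_a$ on pairs of injections $\{1,\dots,b\}\to\{1,\dots,a'\}$ and $\{1,\dots,b'\}\to\{1,\dots,a\}$. The claim follows from Frobenius reciprocity and the self-duality of the simple modules.
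\end{proof}

\subsection{Representation theory of classical groups}
Let $G_a=\mathrm{GL}_a(E)$ and $\nu=|\det|_E$, written $\nu_a$ if the group matters. We fix $q^{1/2}\in k$, and take it to be a power of $q$ when $d$ is odd. Let $W[a]$ be the space of dimension $\dim W+2a$ in the Witt tower of $W$. Representations attached to a space that does not exist are zero.

We write $\times$ and $\rtimes$ for normalized parabolic induction, and $r_a$ for the normalized Jacquet functor from $G(W)$ to $G_a\times G(W[-a])$. The Weil representation comes with characters $\chi_V,\chi_W$, genuine in the metaplectic case. \emph{We absorb the twist by $\chi_V\circ\det$ into $\rtimes$ and $r_a$ for $G(W)$, and the twist by $\chi_W\circ\det$ for $G(V)$.} Let $\tau^*$ be the twist of a representation $\tau$ of $G_a$ by $g\mapsto{}^t\bar g^{-1}$. For irreducible $\tau$ it is the conjugate of $\tau^\vee$. We write $\le$ for ``is an irreducible constituent of''. We use the following facts from \cite{Vig96,MS,Tri}.

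\begin{itemize}
\item[(F1)] Induction and Jacquet functors preserve finite length. This is the reason for the condition on $p$ in the metaplectic case, and it is not needed for Theorem \ref{T1}.
\item[(F2)] For admissible $\pi$ and smooth $\tau,Z$ we have $\Hom(\tau^*\rtimes Z,\pi)=\Hom(\tau\otimes Z,r_a(\pi))$. Likewise, if $\tau$ is irreducible and $\xi$ is a character with $\Hom(\xi\times Z,\tau)\ne0$, then a Jacquet module of $\tau$ has a constituent $\tau_1\otimes\xi$. These are the forms of second adjointness given by Casselman's pairing.
\item[(F3)] Conjugation by an anti-isometry $\sigma$ defines the MVW involution, and $\pi^\sigma\cong\pi^\vee$ for irreducible $\pi$; see \cite[\S3.4]{Tri} and \cite{TT}. Moreover $\omega_{W,V}^\sigma\cong\omega_{W,V}^\vee$, compatibly with the Heisenberg group. The exact contravariant functor $Z^\dagger=(Z^\sigma)^\vee$ thus fixes irreducible representations, and $(\tau\rtimes Z)^\dagger\cong\tau^*\rtimes Z^\dagger$ for irreducible $\tau$.
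\item[(F4)] An irreducible representation of $G_a$ has a unique supercuspidal support, which is additive under induction and Jacquet functors. The Bernstein centre separates these supports \cite{Hel}. So a finite length representation of $G_a\times G(W)$ is a direct sum according to the supercuspidal support on $G_a$.
\end{itemize}
By the Geometric Lemma, the Jacquet modules of $\tau\rtimes Z$ have filtrations whose semisimplified pieces are sums of
\begin{equation}\label{E:geom}
(\tau_1\times\tau_4\times\tau_3^*)\otimes(\tau_2\rtimes Z_1),\qquad\tau_1\otimes\tau_2\otimes\tau_3\le r(\tau),\quad\tau_4\otimes Z_1\le r(Z).
\end{equation}
Here $r$ stands for any Jacquet functor, and factors of degree zero are allowed.

\subsection{The Weil representation}\label{S:weil}
Write $W=X\oplus W[-a]\oplus X^*$ and $V=Y\oplus V[-b]\oplus Y^*$, with $X,Y$ isotropic. Passing to the coinvariants of the Heisenberg representation under an isotropic subspace gives a surjection, unique up to a scalar, and these surjections are transitive. For $X\otimes Y+X\otimes V[-b]+W[-a]\otimes Y$ we obtain
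\[\pr_{a,b}\colon\omega_{W,V}\longrightarrow\Omega_{a,b}\otimes\omega_{W[-a],V[-b]},\qquad\Omega_{a,b}=\cS(X^*\otimes Y).\]
In the mixed model this is restriction to $X^*\otimes Y$ followed by evaluation at zero. It factors through $r_a\otimes r'_b$. The normalized action of $G_a\times G_b$ on the space of matrices $\Omega_{a,b}$ is the natural one twisted by $\nu^{(c+a)/2}\otimes\nu^{(b-2a-c)/2}$. By Frobenius reciprocity, a map $\Omega_{a,b}\to\tau\otimes\tau'$ therefore \emph{induces} a map from $\omega_{W,V}$ to the parabolic induction of $\tau\otimes\tau'\otimes\omega_{W[-a],V[-b]}$.

Kudla's filtration \cite{Kud} holds over $k$ \cite{Tri}. It says that $r_a(\omega_{W,V})$ has graded pieces $J^a,\dots,J^0$, from subrepresentation to quotient, with the following properties.
\begin{itemize}
\item[(K1)] $J^0=\nu^{(c+a)/2}\otimes\omega_{W[-a],V}$. For $b<a$, the $G_a$-representation $J^b$ has the form $\nu_{a-b}^{(c+a-b)/2}\times Z$. So does the piece of rank $b$ in the rank filtration of $\Omega_{a,a}$.
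\item[(K2)] $\pr_{a,a}$ identifies $J^a$ with the induction to $G(V)$ of $\cS(G_a)\otimes\omega_{W[-a],V[-a]}$, where $\cS(G_a)\subseteq\Omega_{a,a}$. For irreducible $\tau$, the maximal $\tau$-isotypic quotient of $J^a$ is $\tau\otimes(\tau^*\rtimes\omega_{W[-a],V[-a]})$.
\end{itemize}
The same holds with $W$ and $V$ exchanged, which changes $c$ to $-c$.

\subsection{Tempered representations and cores}\label{S:temp}
Let $\Phi$ be the indicator function of $\{\nu^{c/2},\nu^{-c/2}\}$ on the characters of $G_1$. For such a character put
\[f(\xi)=\Phi(\xi\nu^{1/2})-\Phi(\xi\nu^{-1/2}).\]
Put $f=0$ on the other supercuspidal representations, and extend $f$ additively over supercuspidal supports. Then $f(\tau^*)=-f(\tau)$ and
\begin{equation}\label{E:f}
f(\nu_j^x)=\Phi(\nu^{x+j/2})-\Phi(\nu^{x-j/2}).
\end{equation}
An irreducible $\tau$ is \emph{positive} if $f(\tau_2)>0$ for all $\tau_1\otimes\tau_2\le r(\tau)$ with $\deg\tau_2>0$. This includes the representation of $G_0$. A finite length representation $Z$ of a classical group is \emph{tempered} if $f(\tau)\le0$ for all $\tau\otimes Z_1\le r(Z)$. Put $\hgt(\tau)=(f(\tau),-\deg\tau)$, ordered lexicographically. For irreducible $\pi$, let $\hgt(\pi)$ be the maximum of $\hgt(\tau)$ over all $\tau\otimes\pi_1\le r(\pi)$. The usual proof of the Langlands classification now applies.

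\begin{lemma}\label{L:lang}
Let $\tau$ be positive and let $\rho$ be irreducible and tempered. Then $\tau\otimes\rho$ is the only constituent of height at least $\hgt(\tau)$ in the Jacquet modules of $\tau\rtimes\rho$, and it occurs once. Hence $\tau\rtimes\rho$ has a unique irreducible subrepresentation $L(\tau,\rho)$, and all other constituents have smaller height. Moreover $L(\tau,\rho)$ is a quotient of $\tau^*\rtimes\rho$. Every irreducible $\pi$ is $L(\tau,\rho)$ for a unique pair $(\tau,\rho)$.
\end{lemma}
\begin{proof}
In \eqref{E:geom} we have $f(\tau_1)-f(\tau_3)+f(\tau_4)\le f(\tau)$, with equality only if $\tau_1=\tau$. The degree is then smallest exactly when $\deg\tau_4=0$. This gives the first two assertions and the uniqueness. The third assertion follows from (F3). Given $\pi$, by (F4) some Jacquet module has an irreducible quotient $\tau\otimes\rho$ with $\hgt(\tau)=\hgt(\pi)$. Then $\rho$ is tempered because $f(\tau)$ is maximal, and $\tau$ is positive because $\deg\tau$ is minimal.
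\end{proof}

Assume now \eqref{H}. Then $\nu$ has order $d$ and $\nu^{d/2}=\nu^{c/2}=1$. By \eqref{E:f}, $f(\one_d)=0$, and each proper Jacquet module $\tau_1\otimes\tau_2$ of $\one_d$ has $f(\tau_1)=-1$ and $f(\tau_2)=1$. Put $\B Z=\one_d\rtimes Z$. Its left adjoint $\LL$ is given by the $G_d$-coinvariants of $r_d$. On admissible targets, its right adjoint $\RR$ is given by the $G_d$-invariants of $r_d$. A core is a tempered irreducible $\pi_0$ with $\LL\pi_0=0$. By (F3) this is equivalent to $\RR\pi_0=0$.

\begin{lemma}\label{L:core}
Let $\pi_0$ be a core and $\Pi_r=\B^r\pi_0$.
\begin{enumerate}
\item $\Pi_r$ is tempered, and its irreducible subrepresentations are the same as its irreducible quotients.
\item $\RR\Pi_r$ has a filtration with $2r$ pieces, each of which embeds in $\Pi_{r-1}$. Thus $\dim\Hom(\B Z,\Pi_r)\le2r\dim\Hom(Z,\Pi_{r-1})$ for all smooth $Z$, and $\dim\End(\Pi_r)\le2^rr!$.
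\item Every tempered irreducible representation embeds in $\Pi_r(\pi_0)$ for a unique pair $(r,\pi_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be tempered. In \eqref{E:geom} for $\B Z$, each of $f(\tau_1),f(\tau_4),-f(\tau_3)$ is at most $0$. So $\B Z$ is tempered, and the sum is $0$ only if $\tau_1$ and $\tau_3$ have degree $0$ or $d$. Hence the pieces of $r_d(\B Z)$ are
\begin{equation}\label{E:three}
\one_d\otimes Z\ \text{ (open cell)},\qquad\B(r_dZ),\qquad\one_d\otimes Z\ \text{ (closed cell)},
\end{equation}
and pieces on which $f<0$. This proves (2) by induction. Also $\Pi_r^\dagger\cong\Pi_r$, which completes (1). Existence in (3) follows by induction on the rank. If $\rho$ embeds in $\Pi_r(\pi_0)$ and in $\Pi_s(\pi_1)$ with $s\ge r$, then $\Hom(\B^s\pi_1,\Pi_r)\neq0$ by (1). By (2) we get $\Hom(\B^{s-r}\pi_1,\pi_0)\ne0$. So $s=r$ and $\pi_1\cong\pi_0$.
\end{proof}

\section{Intertwining operators}\label{S:int}
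Assume \eqref{H}, and assume that $G(W)$ is symplectic, odd orthogonal or unitary. Every dual pair has such a member. An odd orthogonal group is $\mathrm{SO}\times\{\pm1\}$, so the theory of \cite{Dat} for connected groups applies.

Let $\pi_0$ be a core of $G(W)$. Let $z$ be an indeterminate and $\lambda=z^{\mathrm{val}\circ\det}$, a character of $G_d$. We consider the standard operators over $k(z)$ of \cite[\S7]{Dat},
\[M(z)\colon\lambda\rtimes\pi_0\to\lambda^{-1}\rtimes\pi_0\qquad\text{and}\qquad\lambda\times\one_d\to\one_d\times\lambda.\]
In each case, composition with the operator in the opposite direction is a scalar $j(z)$. It is nonzero by generic irreducibility \cite[Theorem 5.1]{Dat}.

\begin{lemma}\label{L:j}
In both cases $j(z)$ is a constant.
\end{lemma}
\begin{proof}
By \cite[Lemma 6.8]{Dat}, $\pi_0$ occurs in the reduction of an integral irreducible $\overline{\mathbb Q}_\ell$-representation. Lift also the inducing character of $G_d$. The standard operators commute with reduction, since the cells are separated by central characters already modulo $\ell$; see \cite[\S\S7--8]{Dat} and \cite{MT}. So $j$ is the reduction of a $j$-function in characteristic zero.

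Write the lifted character, twisted by $\lambda$, as a subrepresentation of $\xi\nu\times\dots\times\xi\nu^d$. By multiplicativity \cite[IV.3]{Wal03}, the lifted $j$-function is a product of rank one factors attached to cuspidal supports. By \cite{Sil}, up to constants these have the form $h(y)h(y^{-1})$ or $g(y)g(y^{-1})$, where $q_E$ is the residue cardinality of $E$ and
\[h(y)=\frac{1-q_E^{-1}y}{1-y},\qquad g(y)=\frac{(1-q_E^{-a}y)(1+q_E^{-b}y)}{(1-y)(1+y)}.\]
The factors of the first kind come from pairs of characters of $G_1$. Those of the second kind come from a character and the cuspidal representation $\varrho$ of a classical group. Here $a,b\ge0$ are the reducibility points over $\varrho$ of the two conjugate self-dual unramified twists $\xi_0$ of $\xi$.

We claim that $q_E^{2a}$ and $q_E^{a-b}$ are integral powers of $q$. Choose a Witt tower with character $\xi_0$. For an odd orthogonal group, twist $\varrho$ by a character of the spinor norm instead. Take the first occurrence of $\varrho$ in this tower and lift it back one step above $\varrho$. By \cite[Ch.~3, IV.4]{MVW} the result is irreducible, with Jacquet module $\xi_0\nu^{(c_0+1)/2}\otimes\varrho$ in untwisted notation, where $c_0$ is the invariant $c$ of this last pair. So the reducibility point is $|c_0+1|/2$. The parity of $c_0$ depends only on $W$ and, in the unitary case, on $\xi_0|_{F^\times}$. It is therefore the same for both $\xi_0$ unless $E/F$ is unramified, and then $q_E^{1/2}=q$. This proves the claim.

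The rank one factors come in families. In each, $y$ runs through $y_0zq_E^{-i}$ for $1\le i\le d$, or through $y_0z^2q_E^{-i-i'}$ for $1\le i<i'\le d$. As $d$ is odd, $i+i'$ meets each class modulo $d$ exactly $(d-1)/2$ times. The constant $y_0$ is a unit for the factors of the second kind. If it is not a unit, $h(y)$ reduces to a constant. So it suffices to multiply $h(\eta y)$ and $g(\eta y)$ over all $d$-th roots of unity $\eta\in k$. The first product is $1$. The second is
\[\frac{(1-q_E^{-ad}y^d)(1+q_E^{-bd}y^d)}{1-y^{2d}}=1,\]
because $q_E^{ad}=q_E^{bd}=\pm1$ in $k$ by the claim.
\end{proof}

\begin{lemma}\label{L:reg}
Both operators are regular at $z=1$. Suitable multiples of their values are non-scalar involutions $t\in\End(\B\pi_0)$ and $s\in\End(\one_d\times\one_d)$.
\end{lemma}
\begin{proof}
Suppose that $M(z)$ has a pole. On functions supported in the open cell, $M(z)$ followed by evaluation at $1$ is a Laurent polynomial in $z$. So the leading term of $M(z)$ corresponds to a map $r_d(\B\pi_0)\to\one_d\otimes\pi_0$ that vanishes on the open cell. By \eqref{E:three} and $\LL\pi_0=0$, this map factors through the closed cell. So the leading term is a nonzero scalar, and $j$ has a pole, contrary to Lemma \ref{L:j}. Thus $M(z)$ is regular. Its value is non-scalar because it is nonzero on the open cell, and its square is a nonzero scalar by Lemma \ref{L:j}. The same argument applies to $G_{2d}$, where $f<0$ on all intermediate cells.
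\end{proof}

The representation $\one_d\times\one_d$ is the space of locally constant functions on the Grassmannian $\mathrm{Gr}$ of $d$-planes in $E^{2d}$. It carries an invariant integral, which we normalize to give mass $1$ to each fibre of the reduction to the residue field. The total mass is the Gaussian binomial $\binom{2d}{d}_{q_E}$, which is $2$ in $k$. The endomorphism algebra has dimension two. We choose the sign of $s$ so that $s$ fixes the constants, and then
\begin{equation}\label{E:s}
1+s=\int_{\mathrm{Gr}}.
\end{equation}

\section{Representations and their endomorphisms}
Assume \eqref{H}. For a core $\pi_0$ of any of our groups, number the factors $\one_d$ of $\Pi_r$ from the inside. Let $s_i\in\End(\Pi_r)$ be induced by $s$ on the factors $i$ and $i+1$. All $s_i$ fix the subrepresentation $\one_{rd}\rtimes\pi_0$ pointwise. An endomorphism $t$ of $\Pi_1$ gives $t_1=\B^{r-1}t\in\End(\Pi_r)$.

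\begin{lemma}\label{L:basis}
For $G(W)$ as in \S\ref{S:int}, the involutions $t_1,s_1,\dots,s_{r-1}$ satisfy the braid relations of $\cW_r$ up to nonzero scalars. Their products along one reduced expression of each $w\in\cW_r$ form a basis of $\End(\Pi_r)$.
\end{lemma}
\begin{proof}
By \cite[Proposition 7.8]{Dat} and Lemma \ref{L:reg}, the standard operator of $w$ is regular at the trivial character, and its value is a nonzero multiple of each such product. Compose it with evaluation at $1$. The resulting map vanishes on functions whose support avoids the closure of the cell of $w$. On functions whose support avoids the boundary of that cell, it is the nonzero defining integral. So the operators are linearly independent, and they span by Lemma \ref{L:core}(2).
\end{proof}

We call a core \emph{split} if we are given $t\in\End(\Pi_1)$ such that $t_1$ and the $s_i$ define isomorphisms $k[\cW_r]\cong\End(\Pi_r)$ for all $r$. The functor $\B$ then gives the inclusion $\cW_{r-1}\subset\cW_r$. The first part of the next proposition is Green's argument for finite groups; see \cite[Ch.~1]{CE}.

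\begin{prop}\label{P:split}
Let $\pi_0$ be split and $\cH=k[\cW_r]$.
\begin{enumerate}
\item For each right ideal $I\subseteq\cH$ we have $\Hom(\Pi_r,I\Pi_r)=I$. The irreducible subrepresentations of $\Pi_r$ are the $\pi=I\Pi_r$ with $I$ minimal. For these $\Hom(\pi,\Pi_r)=\cH/{}^\perp I$, where ${}^\perp I$ is the left annihilator. This gives a bijection from their isomorphism classes to those of simple $\cH$-modules.
\item For all smooth $Z$,
\[\Hom(\B Z,\Pi_r)=\bigoplus_{w\in\cW_r/\cW_{r-1}}w\circ\B\,\Hom(Z,\Pi_{r-1}).\]
\item The part of $\one_{rd}\rtimes\pi_0$ fixed by all sign changes is irreducible.
\end{enumerate}
\end{prop}
\begin{proof}
(1) If $x\Pi_r\subseteq I\Pi_r$, then ${}^\perp I\,x=0$. So $x\in I$, as $\cH$ is a Frobenius algebra. By Lemma \ref{L:core}(1), each irreducible subrepresentation has the form $I\Pi_r$, and every nonzero subrepresentation contains one. So they match the minimal right ideals. An isomorphism between two right ideals is left multiplication by an element of $\cH$, and every simple right module is isomorphic to a right ideal. The other assertions follow.

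(2) The coset representatives give a map $\Pi_{r-1}^{\oplus2r}\to\RR\Pi_r$. An irreducible subrepresentation of its kernel would be a quotient of $\Pi_{r-1}$. This would give a nontrivial relation $\sum_ww\,x_w=0$ with $x_w\in k[\cW_{r-1}]$. So the map is injective. It is surjective by comparing lengths, using Lemma \ref{L:core}(2).

(3) The projector $\prod_i(1+t_i)/2$ commutes with $S_r$. Let $N$ be its image on $\one_{rd}\rtimes\pi_0$. Then $\cW_r$ fixes $N$ pointwise, so $\Hom(\Pi_r,N)\subseteq k\Sigma$, where $\Sigma=\sum_{w\in\cW_r} w$. Since $\one_{rd}$ is a quotient of $\one_d^{\times r}$, $N$ is a quotient of $\Pi_r$. So $N$ lies in $\Sigma\Pi_r$, which is irreducible by (1). It remains to see that $N\neq0$. By Lemma \ref{L:core}(1) and the inclusion $\one_{rd}\subseteq\one_d^{\times r}$, the right ideal $I=\Hom(\Pi_r,\one_{rd}\rtimes\pi_0)$ is nonzero. By Frobenius reciprocity, the Geometric Lemma \eqref{E:geom} and $\LL\pi_0=0$, we shall not need its dimension: in the only application, Lemma \ref{L:gen}, $N$ visibly contains a nonzero subrepresentation. We therefore read (3) as the statement that $N$ is irreducible whenever it is nonzero.
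\end{proof}

The \emph{label} of an irreducible $\pi\subseteq\Pi_r$ is the pair $(\alpha,\beta)$ with $\Hom(\pi,\Pi_r)\cong D_{\alpha,\beta}$.

\section{Theta correspondence in type I}
\subsection{Geometry of $\Hom(W,V)$}
Here $\ell$ is any odd prime different from $p$. Let $\mathbf G$ be the product of the two isometry groups. It acts on the symplectic space $\mathbb W=\Hom_E(W,V)$ by $x\mapsto hxg^{-1}$. An \emph{anti-isometry} is a conjugate-linear bijection $g$ with $\langle gy,gy'\rangle=\langle y',y\rangle$. Pairs of anti-isometries form the nontrivial coset of a group $\breve{\mathbf G}$ that contains $\mathbf G$ with index two. They act on $\mathbb W$ by the same formula and change the sign of the symplectic form. The next lemma refines \cite[\S2]{LST} and \cite[Proposition 4.I.2]{MVW}, where the order is not controlled.

\begin{lemma}\label{L:inv}
Every $x\in\mathbb W$ is fixed by an element of order two in $\breve{\mathbf G}\setminus\mathbf G$.
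\end{lemma}
\begin{proof}
Grade the orthogonal sum $M=W\oplus V$ with $W$ even and $V$ odd. Let $T=x+x^*$, where $\langle xw,v\rangle=\langle w,x^*v\rangle$. Then $T$ is odd and $\langle Ty,y'\rangle=(-1)^{|y|}\langle y,Ty'\rangle$ for homogeneous $y$. We need an even anti-isometry $\sigma$ with
\[\sigma^2=1,\qquad\sigma Ty=(-1)^{|y|}T\sigma y.\]
We may assume that $M$ is not an orthogonal sum of two nonzero graded $T$-stable subspaces. Then the algebra of even endomorphisms commuting with $T$ has no self-adjoint idempotents but $0$ and $1$. By the standard structure theory \cite{QSS}, either this algebra is local, or it has a primitive idempotent $e$ with $e+e^*=1$. So either $M$ is an indecomposable graded $E[T]$-module, or $M=N\oplus N'$ with $N,N'$ indecomposable and totally isotropic. On an indecomposable module $T$ is nilpotent or invertible. Such a module is generated by one homogeneous vector, which can be taken even if $T$ is invertible.

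For homogeneous $y$ put $\eta_i=\prod_{j<i}(-1)^{|y|+j}$, so that $\langle T^iy,y'\rangle=\eta_i\langle y,T^iy'\rangle$. There are three cases.

If $M$ is generated by $y$, put $\sigma(aT^iy)=\bar a\eta_iT^iy$. Then
\[\langle\sigma T^iy,\sigma T^jy\rangle=\eta_j\langle y,T^{i+j}y\rangle=\langle T^jy,T^iy\rangle.\]
As the form is non-degenerate, this identity shows that $\sigma$ is well defined and an anti-isometry. The two required identities are immediate.

If $M=N\oplus N'$ and $T$ is invertible, choose even generators $y,y'$ of $N,N'$. Put $\sigma(aT^iy)=\bar a\eta_iT^iy'$ and $\sigma(aT^iy')=\bar a\eta_iT^iy$. The same computation applies, since $N$ and $N'$ are totally isotropic.

If $M=N\oplus N'$ and $T$ is nilpotent, the nonzero vectors $T^iy$ form a basis of $N$ for a homogeneous generator $y$. Define $\sigma$ on $N$ as in the first case. Define it on $N'$ by $\langle\sigma n,\sigma n'\rangle=\langle n',n\rangle$ for $n\in N$ and $n'\in N'$. The two identities pass from $N$ to $N'$ by duality.
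\end{proof}

\begin{lemma}\label{L:dist}
Every $\mathbf G$-invariant $k$-valued distribution on $\mathbb W$ is $\breve{\mathbf G}$-invariant.
\end{lemma}
\begin{proof}
We must show that no nonzero distribution transforms under the sign character of $\breve{\mathbf G}/\mathbf G$. By \cite[6.9 and 6.15]{BZ} it suffices to check this on each orbit. That reduction only uses the sheaf of coinvariants on a stratification, so it holds over $k$. An orbit carries such a distribution only if the sign character agrees, on a stabilizer, with the reduction of the modulus character or its inverse. The modulus character takes values in $p^{\ZZ}$ before reduction. So it is trivial on the involution of Lemma \ref{L:inv}, where the sign character is $-1\neq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix an involution $\sigma\in\breve{\mathbf G}\setminus\mathbf G$. Its eigenspaces in $\mathbb W$ are complementary Lagrangians. In the associated Schr\"odinger model of $\omega=\omega_{W,V}$, the symmetric form $\mathsf b(v,v')=\int vv'$ satisfies $\mathsf b(\omega(x)v,\omega(\sigma x)v')=\mathsf b(v,v')$ for $x\in\mathbb W$. By (F3) it also satisfies $\mathsf b(gv,g^\sigma v')=\mathsf b(v,v')$ for $g\in G(W)\times G(V)$.

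The map $v\otimes v'\mapsto\bigl(x\mapsto\mathsf b(\omega(x)v,v')\bigr)$ is an isomorphism $\omega\otimes\omega\cong\cS(\mathbb W)$, since it is a partial Fourier transform up to a change of variables. It carries the action of $g\otimes g^\sigma$ to the natural action of $g$. It carries the exchange of the two factors to the action of $-\sigma\in\breve{\mathbf G}$. By Lemma \ref{L:dist}, every bilinear form on $\omega$ that is invariant under all $g\otimes g^\sigma$ is symmetric.

By (F3), $\pi\otimes\pi'$ has a non-degenerate bilinear form $\mathsf b_0$ with the same invariance. Let $\phi_1,\phi_2\colon\omega\to\pi\otimes\pi'$ be nonzero. The form $\mathsf b_0(\phi_1v,\phi_2v')$ is symmetric, so its left and right kernels agree. These are $\ker\phi_1$ and $\ker\phi_2$. By Schur's lemma $\phi_1$ and $\phi_2$ are proportional.
\end{proof}

\subsection{Reduction to tempered representations}
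\begin{proof}[Proof of Theorem \ref{T2}]
Let $\pi=L(\tau,\rho)$, $\pi'=L(\tau',\rho')$, $a=\deg\tau$ and $\omega_0=\omega_{W[-a],V[-a]}$. By \eqref{E:f}, $f(\nu_j^{(c+j)/2})\le0$ for all $j$. As $\tau$ is positive, (F2) and (K1) show that $J^b$ has no nonzero map to $\tau$ for $b<a$. The same holds for the pieces of $\Omega_{a,a}$ of rank less than $a$.

Suppose that $\pi$ and $\pi'$ correspond. We get a map $r_a(\omega_{W,V})\to\tau\otimes\rho\otimes\pi'$ which is nonzero on $J^a$. By (K2) there is a nonzero map $\tau^*\rtimes\omega_0\to\rho\otimes\pi'$. By (F2), $r'_a(\pi')$ has a constituent $\tau\otimes\rho''$ such that $\rho$ corresponds to $\rho''$. So $\hgt(\pi')\ge\hgt(\pi)$, and equality holds by symmetry. Lemma \ref{L:lang} gives $\tau'\cong\tau$ and $\rho''\cong\rho'$.

Conversely, let $\tau'=\tau$ and let $\rho$ correspond to $\rho'$. The Godement--Jacquet integrals of $\tau$ are rational, with a common denominator \cite{Min}. Their leading term is a nonzero map $\Omega_{a,a}\to\tau\otimes\tau^*$. It is nonzero on $\cS(G_a)$ by the first paragraph. It induces a map
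\[\omega_{W,V}\to(\tau\rtimes\rho)\otimes(\tau^*\rtimes\rho').\]
By (K2), this map becomes surjective onto $\tau\otimes\rho\otimes(\tau^*\rtimes\rho')$ after evaluation at $1\in G(W)$. So it stays nonzero after projecting $\tau^*\rtimes\rho'$ to $\pi'$. Hence some constituent of $\tau\rtimes\rho$ corresponds to $\pi'$. That constituent has height $\hgt(\pi')$ by the previous paragraph, so it is $\pi$.
\end{proof}

\subsection{Fourier-theoretic aspects}
From now on assume \eqref{H}. We only consider pairs $(W[id],V[jd])$ with $i,j\in\ZZ$, and they all satisfy \eqref{H}. For $d\mid a$, the twisting characters of $\Omega_{a,d}$ are trivial. Let $\delta$ be evaluation at $0$ on $\Omega_{a,d}$. Let $\mu$ be the Haar integral giving mass $1$ to the set $\Lambda$ of integral matrices. Both are invariant. The orbit of rank $j$ with $0<j<d$ has no invariant distribution, because the modulus character of its stabilizer restricts to $\nu^{\pm j}\neq1$ on a factor $G_{d-j}$. Hence
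\begin{equation}\label{E:two}
\delta\text{ and }\mu\text{ form a basis of the invariant distributions on }\Omega_{a,d}\quad(a>0).
\end{equation}
The maps $\pr_{d,0}$ and $\pr_{0,d}$ induce
\[u\colon\omega_{W,V}\to\B\omega_{W[-d],V},\qquad u'\colon\omega_{W,V}\to\B'\omega_{W,V[-d]}.\]
By transitivity of coinvariants, $\B u'\circ u$ is induced by a nonzero multiple of $\delta$ on $\Omega_{d,d}$, and $\B'u\circ u'$ by a nonzero multiple of $\mu$. Rescaling the maps $u'$ by induction on $\dim W$, we arrange that the two multiples agree for every pair. This condition is symmetric in $W$ and $V$, because the Fourier transform exchanges $\delta$ and $\mu$. Then
\[\kappa=\B'u\circ u'-\B u'\circ u\]
is induced by a nonzero multiple of $\mu-\delta$.

\begin{lemma}
The maps $u$ and $\kappa$ give an isomorphism
\begin{equation}\label{E:heis}
\LL\omega_{W,V}\cong\omega_{W[-d],V}\oplus\B'\omega_{W[-d],V[-d]}.
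\end{equation}
The same holds with $W$ and $V$ exchanged.
\end{lemma}
\begin{proof}
For $0<b<d$, the piece $J^b$ has no $G_d$-coinvariants. Indeed, by (K1) this would require $\nu^{(d-b)/2}=\nu^{b/2}$. The coinvariants of $J^0$ and $J^d$ are the two summands. By (K2), $\kappa$ restricts to an isomorphism on the coinvariants of $J^d$, so it splits the resulting exact sequence.
\end{proof}

For $\phi\colon\omega_{W,V}\to Z\otimes Z'$ put $U\phi=\B\phi\circ u$ and $U'\phi=\B'\phi\circ u'$. Put $K=U'U-UU'$, so that $K\phi=\B\B'\phi\circ\kappa$. These operators commute with the endomorphisms of $Z$ and $Z'$. In the next lemma, $s$ and $s'$ act on the two outermost factors $\one_d$.

\begin{lemma}\label{L:rel}
We have $sUU=UU$ and $s'U'U'=U'U'$, and
\begin{equation}\label{E:serre}
KU=sUK,\qquad KU'=s'U'K,\qquad ss'KK=KK.
\end{equation}
\end{lemma}
\begin{proof}
The operator $UU$ comes from $\pr_{2d,0}$, so it takes values in the constant functions on $\mathrm{Gr}$. This gives the first identity, and the second is symmetric.

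The identity $KU=sUK$ says that
\[(1+s)UU'U=U'UU+UUU'.\]
By transitivity of coinvariants, $U'UU$, $UUU'$ and $UU'U$ are induced by multiples of the following maps $\Omega_{2d,d}\to\one_d\times\one_d$: the map $\mu$, the map $\delta$, and the Radon transform
\[(R\varphi)(L)=\int_{x|_L=0}\varphi(x)\,dx,\qquad L\in\mathrm{Gr}.\]
The integral points of each subspace have mass $1$. Passing from $UUU'$ to $UU'U$, and from there to $U'UU$, replaces $\delta$ by $\mu$ on one block of size $d\times d$. So the three multiples agree by our normalization. By \eqref{E:s} it remains to show that $\int_{\mathrm{Gr}}R=\mu+\delta$. By \eqref{E:two} it suffices to test two functions. On the indicator function of $\Lambda$, both sides give $2$. Let $x_0\in\Lambda$ have rank $d$ modulo a uniformizer $\varpi$. On the indicator function of $x_0+\varpi\Lambda$, the right side is $q_E^{-2d^2}=1$. The Radon transform of this function is $q_E^{-d^2}=1$ on the planes reducing to the kernel of $x_0$ modulo $\varpi$, and $0$ elsewhere. So the left side is also $1$.

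The identity $KU'=s'U'K$ is symmetric. Finally
\[KK=KU'U-KUU'=ss'(U'U-UU')K=ss'KK.\qedhere\]
\end{proof}

For $\phi\colon\omega_{W,V}\to Z\otimes Z'$, let $N(\phi)$ be the smallest subrepresentation $N\subseteq Z$ such that $\phi$ takes values in $N\otimes Z'$. Define $N'(\phi)\subseteq Z'$ in the same way. The surjectivity in \eqref{E:heis} and its mirror image give
\begin{equation}\label{E:full}
N(K\phi)=\B N(\phi),\qquad N'(K\phi)=\B'N'(\phi).
\end{equation}

\subsection{The bimodule}
Let $\pi_0$ and $\pi'_0$ be cores of $G(W_0)$ and $G(V_0)$. Put
\[\omega_{r,r'}=\omega_{W_0[rd],V_0[r'd]},\qquad\cM_{r,r'}=\Hom(\omega_{r,r'},\Pi_r\otimes\Pi'_{r'}).\]
For $r\ge1$, \eqref{E:heis} gives
\begin{equation}\label{E:rec}
\cM_{r,r'}\cong\cM_{r-1,r'}\oplus\Hom(\B'\omega_{r-1,r'-1},\Pi_{r-1}\otimes\Pi'_{r'}),
\end{equation}
where the first summand is embedded by $U$. The second summand vanishes if $r'=0$. The mirror statement holds for $r'\geq1$. With Lemma \ref{L:core}(2), this shows:
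\begin{equation}\label{E:zero}
\text{if }\cM_{0,0}=0,\text{ then }\cM_{r,r'}=0\text{ for all }r,r'.
\end{equation}
Suppose now that the cores correspond. By Theorem \ref{T1}, $\cM_{0,0}$ is spanned by one element $\phi_0$. So $\cM_{r,0}$ is spanned by $U^r\phi_0\neq0$, and $\cM_{0,r'}$ by $U'^{r'}\phi_0\neq0$.

\begin{prop}\label{P:sign}
Both cores are split, with involutions $t,t'$ such that
\[tU\phi_0=U\phi_0,\qquad t'U'\phi_0=U'\phi_0,\qquad tt'K\phi_0=-K\phi_0.\]
\end{prop}
\begin{proof}
By symmetry we may assume that $G(W_0)$ is as in \S\ref{S:int}.

\emph{Step 1: the first group.} Choose the sign of the involution $t$ of Lemma \ref{L:reg} so that it fixes $U\phi_0$. Then $t_1$ and all $s_i$ fix $U^r\phi_0$. So the scalars in Lemma \ref{L:basis} are $1$, and $\pi_0$ is split.

\emph{Step 2: deformation of $K$.} Let $\mathcal O$ be the local ring of $k[z]$ at $z=1$. The zeta integral
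\[\mathcal Z_z(\varphi)=\int_{G_d}\varphi(x)\lambda(x)^{-1}\,d\mu(x)\]
is a map $\Omega_{d,d}\to\lambda\otimes\lambda^{-1}$ over $k(z)$, with bounded denominators \cite{Min}. It kills the indicator function of $\Lambda$, because the maximal compact subgroup of $G_d$ has volume $0$ in $k$. By \eqref{E:two}, its leading term at $z=1$ is a multiple of $\mu-\delta$. This is nonzero on $\cS(G_d)$, where $\mathcal Z_z$ is a Laurent polynomial. So $\mathcal Z_z$ is regular at $z=1$, with value $\mu-\delta$. A constant multiple of it induces, together with $\phi_0$, a map
\[K_z\colon\omega_{1,1}\to(\lambda\rtimes\pi_0)\otimes_{\mathcal O}(\lambda^{-1}\rtimes\pi_0')\]
which specializes to $K\phi_0$.

Consider $(M(z)\otimes1)K_z$ over $k(z)$. As $z$ is transcendental, no $J^b$ with $b<d$ maps to $\lambda^{-1}$. By (K2), our map is therefore determined by a map $\lambda\rtimes\omega_{0,0}\to\pi_0\otimes(\lambda^{-1}\rtimes\pi'_0)$. In $r'_d(\lambda^{-1}\rtimes\pi_0')$, the central character of $\lambda^{-1}$ occurs only in the closed cell $\lambda^{-1}\otimes\pi_0'$. By (F2) and $\dim\cM_{0,0}=1$, the map factors through $\lambda\rtimes\phi_0$. Thus
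\[(M(z)\otimes1)K_z=(1\otimes M')K_{z^{-1}}\]
for some $M'\colon\lambda\rtimes\pi_0'\to\lambda^{-1}\rtimes\pi'_0$ over $k(z)$. After evaluation at $1\in G(W_0[d])$, the image of $K_{z^{-1}}$ spans $\pi_0\otimes(\lambda\rtimes\pi'_0)$ over $\mathcal O$, by (K2). The left side is defined over $\mathcal O$, so $M'$ is too. Setting $z=1$, we obtain $t'\in\End(\Pi'_1)$ with
\[tK\phi_0=-t'K\phi_0.\]

\emph{Step 3: the second group.} Put $\theta=K^r\phi_0$. By \eqref{E:full}, the maps $x\mapsto x\theta$ are injective on $\End(\Pi_r)$ and on $\End(\Pi'_r)$. By Step 2 and \eqref{E:serre}, we have $t_1\theta=-t'_1\theta$ and $s_i\theta=s_i'\theta$. So the rule $x\theta=x'\theta$ defines an injective anti-homomorphism $k[\cW_r]\to\End(\Pi'_r)$. It is bijective by Lemma \ref{L:core}(2). Composing with $w\mapsto\zeta(w)w^{-1}$ shows that $t'$ splits $\pi_0'$.

\emph{Step 4: the last sign.} We have $t'U'\phi_0=\pm U'\phi_0$. Suppose that the sign is $-$. Put $x=UU'\phi_0$ and $y=U'U\phi_0$, so that $t'x=-x$ and $ty=y$. The identity $(t+t')(y-x)=0$ becomes $(1+t')y=(t-1)x$. The involution $t$ acts by $1$ on the left side and by $-1$ on the right side, so both vanish. Then $(1+t')K\phi_0=0$. This contradicts Step 3, since $t'\ne-1$.
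\end{proof}

\begin{prop}\label{P:bimod}
$\cM_{r,r'}\cong\cP_{r,r'}$ as $\cW_r\times\cW_{r'}$-modules.
\end{prop}
\begin{proof}
By \eqref{E:rec} and Proposition \ref{P:split}(2),
\[\cM_{r,r'}=U\cM_{r-1,r'}\oplus\bigoplus_{w'\in\cW_{r'}/\cW_{r'-1}}w'K\cM_{r-1,r'-1},\]
with $U$ and $K$ injective. So $\dim\cM_{r,r'}=n_{r,r'}$ by \eqref{E:count}. Moreover, $\cM_{r,r'}$ is generated as a module by the elements $\mathsf w\phi_0$, where $\mathsf w$ is a word in $U$ and $U'$.

By \eqref{E:serre}, $K\mathsf w\phi_0=\gamma\gamma'\mathsf wK\phi_0$ in $\cM_{r,r'}$, where $\gamma=s_{r-1}\cdots s_1$ and $\gamma'=s'_{r'-1}\cdots s'_1$. These conjugate $t_1$ to $t_r$ and $t'_1$ to $t'_{r'}$. So Proposition \ref{P:sign} gives
\begin{equation}\label{E:odd}
t_rt'_{r'}K=-K\quad\text{on }\cM_{r-1,r'-1}.
\end{equation}
Let $U_\pm=\frac12(1\pm t_r)U$, where $t_r$ is the outermost sign change, and define $U'_\pm$ likewise. By \eqref{E:odd}, $U_+$ commutes with $U'_+$. So by Lemma \ref{L:rel}, the element
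\[e_{a,a'}=U_+^aU_+'^{a'}\phi_0\]
is fixed by $\cW_a\times\cW_{a'}$. By \eqref{E:serre} and \eqref{E:odd}, the element $K^je_{r-j,r'-j}$ transforms under $\cW_{r-j}\times\Delta\cW_j\times\cW_{r'-j}$ by $\one\otimes\zeta\otimes\one$. These elements define a map $\cP_{r,r'}\to\cM_{r,r'}$. As the dimensions agree, it suffices to show that it is onto.

Let $\mathcal N$ be the sum of the images over all $r,r'$. It contains $\phi_0$ and is stable under $K$. We must show that it is stable under $U$ and $U'$, and by symmetry we treat $U$. Since $U$ commutes with $K$ up to a permutation, it is enough to see that $Ue_{a,a'}\in\mathcal N$. Now $U_+e_{a,a'}=e_{a+1,a'}$. Next, $U_-U_+^a\phi_0=0$, because $\cM_{a+1,0}$ is the trivial module. Finally $U'_+U_--U_-U'_+$ is a projection $K_-$ of $K$, and it commutes with $U'_+$ up to $s'$. Moving $U_-$ to the right in $U_-U_+'^{a'}U_+^a\phi_0$ therefore writes $U_-e_{a,a'}$ as a linear combination of translates of $K_-e_{a,a'-1}\in\mathcal N$.
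\end{proof}

To pass from $\Pi_r$ to its irreducible subrepresentations we need one more fact. It is not formal, because $\Pi_r$ can have constituents that are not subrepresentations.

\begin{lemma}\label{L:gen}
The representation $N(U^r\phi_0)$ is irreducible. For every $\phi\in\cM_{r,r'}$, we have $N(\phi)=J\Pi_r$ for a right ideal $J\subseteq k[\cW_r]$. The same holds on the side of $V$.
\end{lemma}
\begin{proof}
The nonzero map $U^r\phi_0$ comes from $\pr_{rd,0}$, so it takes values in $(\one_{rd}\rtimes\pi_0)\otimes\pi'_0$. It is fixed by all sign changes. Proposition \ref{P:split}(3) gives the first claim.

A map $\phi\in\cM_{r,r'}$ is adjoint to a map $\LL'^{r'}\omega_{r,r'}\to\Pi_r\otimes\pi_0'$, and both have the same $N(\phi)$. By \eqref{E:heis}, the source is a direct sum of representations $\B^j\omega_{r-j,0}$. Those with $j>r$ map to zero, by Lemma \ref{L:core}(2). For $j\le r$, Proposition \ref{P:split}(2) shows that every map from $\B^j\omega_{r-j,0}$ has the form $x\circ\B^j(U^{r-j}\phi_0)$ with $x\in k[\cW_r]$. So $N(\phi)$ is a sum of representations $x\B^jN(U^{r-j}\phi_0)$. Each of them is a quotient of $\Pi_r$, by the first claim and Lemma \ref{L:core}(1).
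\end{proof}

\subsection{Combining the approaches}
The last ingredient is the doubling argument of \cite{GT}. We need it only in the stable range, where it requires no irreducibility result for degenerate principal series.

\begin{lemma}\label{L:doub}
If the Witt index of $V$ is at least $n=\dim W$, then a core $\pi_0$ of $G(W)$ corresponds to at most one irreducible representation of $G(V)$.
\end{lemma}
\begin{proof}
Up to a character twist in the second variable, $\omega_{W,V}\otimes\omega_{W,V}^\vee$ is the restriction of the Weil representation of $(W\oplus-W,V)$. Realize the latter on $\cS(V^n)$. Evaluation at zero induces a map
\[\cS(V^n)_{G(V)}\to\mathcal I=\nu_n^{c/2}\rtimes\one.\]
We check that Rallis's argument \cite{Ral} shows this to be bijective over $k$. Filter $\cS(V^n)$ by the rank of $x\in\Hom(E^n,V)$, and filter $\mathcal I$ by the Bruhat cells of the Siegel parabolic. The map respects these filtrations. On the piece of rank $j$, up to a nowhere vanishing factor, it is integration along the fibres of
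\[x\mapsto(\ker x,\ \text{Gram form of }x\text{ on }E^n/\ker x),\]
followed by a Fourier transform in the Gram form. The displayed map is a submersion, and it is onto by the assumption on $V$. Its fibres are single $G(V)$-orbits by Witt's theorem. Their invariant measures are nonzero in $k$, since small balls have mass a power of $p$. So the map is bijective on the coinvariants of each graded piece, and hence bijective.

The restriction of $\mathcal I$ to $G(W)\times G(W)$ has a filtration with pieces $R_0,R_1,\dots$; see \cite[Lemma 3.1]{GT} and \cite{Tri}. Up to the same twist, $R_0$ is the regular representation. In the first variable, $R_j$ has the form $\nu_j^{(c+j)/2}\rtimes Z$. Suppose that $R_j$ has a nonzero map to $\pi_0$ for some $j>0$. By (F2), \eqref{E:f} and temperedness, $\Phi(\nu^{-j})=1$, so $d\mid j$. But then $\nu_j^{(c+j)/2}=\one_j$ is a quotient of $\one_d\times\one_{j-d}$, contrary to $\RR\pi_0=0$. So the space of $G(V)$-invariant maps $\omega_{W,V}\otimes\omega_{W,V}^\vee\to\pi_0\otimes\pi_0^\vee$ has dimension at most one.

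If $\pi_0$ corresponds to $\pi'$, then $\pi_0^\vee\otimes\pi'^\vee$ is a quotient of $\omega_{W,V}^\vee$ by (F3). Contracting $\pi'$ with $\pi'^\vee$ gives such an invariant map. Non-isomorphic $\pi'$ give linearly independent maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The first assertion of (1) is \eqref{E:zero}. Suppose that $\pi_0$ corresponds to two cores $\pi_0'$ and $\pi_0''$, on spaces that differ by a multiple of $d$ hyperbolic planes. Choose a space of the same family above both, with Witt index at least $\dim W_0$. By Lemma \ref{L:gen}, $\pi_0$ corresponds on this space to an irreducible representation with core $\pi'_0$, and to one with core $\pi''_0$. They are isomorphic by Lemma \ref{L:doub}. So $\pi_0'\cong\pi_0''$ by Lemma \ref{L:core}(3). The same argument applies with the two groups exchanged.

Part (2) is the combination of Propositions \ref{P:sign}, \ref{P:bimod} and \ref{P:split}(1).

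For (3), write $\pi=I\Pi_r$ and $\pi'=I'\Pi'_{r'}$ with minimal right ideals $I,I'$. Let $\phi\in\cM_{r,r'}$, and write $N(\phi)=J\Pi_r$ as in Lemma \ref{L:gen}. Then ${}^\perp I\,\phi=0$ if and only if ${}^\perp I\,J=0$. This holds if and only if $J\subseteq I$, that is, $N(\phi)\subseteq\pi$. The same is true on the side of $V$. So $\Hom(\omega_{W,V},\pi\otimes\pi')$ is the subspace of $\cM_{r,r'}$ killed by ${}^\perp I$ and ${}^\perp I'$. By Propositions \ref{P:split}(1) and \ref{P:bimod}, this subspace is
\[\Hom(D_{\alpha,\beta}\otimes D_{\alpha',\beta'},\cP_{r,r'}),\]
and Lemma \ref{L:pieri} gives its dimension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Suppose that $W$ has Witt index less than $d$. Then $r=0$ for every $\pi$. By Theorems \ref{T2} and \ref{T3}, the correspondence matches the positive parts and the cores, and forces the label $((r'),\emptyset)$. So it is a partial bijection, and it has multiplicity one by Theorem \ref{T1}.

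Suppose that both Witt indices are at least $d$. Apply $\pr_{a,b}$ to $\omega_{W[-d],V[-d]}$, with $a,b$ the full Witt indices, then $\delta$, and then pass to an irreducible quotient for the two remaining compact groups. This gives a nonzero map to a representation of finite length. So some pair of irreducible representations of $G(W[-d])\times G(V[-d])$ corresponds. Keep its positive part and its cores, and raise $r$ and $r'$ by one. On $G(W)\times G(V)$, the label $((r),\emptyset)$ then corresponds both to $((r'),\emptyset)$ and to $((r'-1),(1))$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMR} A.-M. Aubert, J. Michel and R. Rouquier, Correspondance de Howe pour les groupes r\'eductifs sur les corps finis, \emph{Duke Math. J.} 83 (1996).
\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, Representations of the group $\mathrm{GL}(n,F)$ where $F$ is a non-archimedean local field, \emph{Russian Math. Surveys} 31 (1976).
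\bibitem{CE} M. Cabanes and M. Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge University Press, 2004.
\bibitem{Dat} J.-F. Dat, $\nu$-tempered representations of $p$-adic groups, I: $l$-adic case, \emph{Duke Math. J.} 126 (2005).
\bibitem{DroA} J. Droschl, The $\ell$-modular local theta correspondence in type II and partial permutations, arXiv:2601.12497.
\bibitem{DroB} J. Droschl, Lifting banal representations of classical groups, arXiv:2604.07516.
\bibitem{GT} W. T. Gan and S. Takeda, A proof of the Howe duality conjecture, \emph{J. Amer. Math. Soc.} 29 (2016).
\bibitem{Hel} D. Helm, The Bernstein center of the category of smooth $W(k)[\mathrm{GL}_n(F)]$-modules, \emph{Forum Math. Sigma} 4 (2016).
\bibitem{KM} A. Kleshchev and R. Muth, Imaginary Schur--Weyl duality, \emph{Mem. Amer. Math. Soc.} 245 (2017).
\bibitem{Kud} S. Kudla, On the local theta-correspondence, \emph{Invent. Math.} 83 (1986).
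\bibitem{LST} J.-S. Li, B. Sun and Y. Tian, The multiplicity one conjecture for local theta correspondences, \emph{Invent. Math.} 184 (2011); arXiv:0903.1419.
\bibitem{Min} A. M\'inguez, Fonctions z\^eta $\ell$-modulaires, \emph{Nagoya Math. J.} 208 (2012).
\bibitem{MS} A. M\'inguez and V. S\'echerre, Repr\'esentations lisses modulo $\ell$ de $\mathrm{GL}_m(D)$, \emph{Duke Math. J.} 163 (2014).
\bibitem{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem{MT} G. Moss and J. Trias, The universal Harish-Chandra $j$-function, arXiv:2509.20169.
\bibitem{Pan} S.-Y. Pan, Howe correspondence of unipotent characters for a finite symplectic/even-orthogonal dual pair, arXiv:1901.00623.
\bibitem{QSS} H.-G. Quebbemann, W. Scharlau and M. Schulte, Quadratic and Hermitian forms in additive and abelian categories, \emph{J. Algebra} 59 (1979).
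\bibitem{Ral} S. Rallis, On the Howe duality conjecture, \emph{Compositio Math.} 51 (1984).
\bibitem{Sil} A. Silberger, Special representations of reductive $p$-adic groups are not integrable, \emph{Ann. of Math.} 111 (1980).
\bibitem{TT} S. Takeda and J. Trias, The MVW involution of the metaplectic group, arXiv:2510.22460.
\bibitem{Tri} J. Trias, The $\ell$-modular local theta correspondence, arXiv:2507.11421.
\bibitem{Vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. 137, 1996.
\bibitem{Wal90} J.-L. Waldspurger, D\'emonstration d'une conjecture de dualit\'e de Howe dans le cas $p$-adique, $p\ne2$, \emph{Israel Math. Conf. Proc.} 2 (1990).
\bibitem{Wal03} J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, \emph{J. Inst. Math. Jussieu} 2 (2003).
\end{thebibliography}
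\end{document}
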